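\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ta}{\mathtt a}
\newcommand{\tb}{\mathtt b}
\newcommand{\rows}[4]{\begin{matrix}\mathtt{#1}\\ \mathtt{#2}\\ \mathtt{#3}\\ \mathtt{#4}\end{matrix}}

\title{A bijection between Gog and Magog trapezoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit bijection between Gog and Magog trapezoids with any number of diagonals, for the trapezoids of Mills, Robbins and Rumsey and for Krattenthaler's three-parameter extension of them. All these bijections are restrictions of one map on triangles, computed by local moves on arrays of Temperley--Lieb tiles. The map carries the bottom entry of a Gog triangle to the statistic $\beta$. It also carries the number of loops, a statistic which corrects the number of inversions, to the deficiency of the top row of the Magog triangle.
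\end{abstract}

\maketitle

\section{Introduction}

Gog and Magog triangles encode, respectively, alternating sign matrices and totally symmetric self-complementary plane partitions. As a step towards a bijection between them, Mills, Robbins and Rumsey \cite{MRR} conjectured that the two families remain equinumerous when only $k$ diagonals are kept. Zeilberger \cite{Z} proved this with constant term identities. Krattenthaler \cite{K} added a third parameter to these trapezoids and extended the conjecture, see also \cite{F}. Biane and Cheballah \cite{BC1} asked for one bijection on triangles which restricts to the trapezoids for every $k$. The bijections for trapezoids in the literature cover $k\leq 2$ \cite{K,BC1,Be} and a few small shapes \cite{BC2}. Other subfamilies of triangles are matched in \cite{ACG,St,HS}. For the parallel problem on descending plane partitions see \cite{FK,Sc}.

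In this paper we construct such a bijection, and we show that it restricts to Krattenthaler's trapezoids for all values of the three parameters. It uses neither signs nor the involution principle, and the proof relies on no previous enumeration.

The bijection also explains the part played by inversions. The standard procedure of \cite{BC2} lowers the sum of the top row of a Gog triangle by one for each inversion, and it works only for some triangles. We attach to a Gog triangle a system of curves which has one small loop for each inversion, and sometimes further loops. Our bijection lowers the sum of the top row by one for each loop. This total decrease is the exponent of $\tau$ in the weighted enumeration of plane partitions in \cite{DZ}, where its meaning for alternating sign matrices is asked for.

Several ingredients are borrowed. Peled and Romik \cite{PR} cut two rows of tiles into blocks to prove that loop transfer matrices commute. The bracketing rule is that of Lascoux and Sch\"utzenberger \cite{LS}, and related operators on $0$-Hecke words appear in \cite{MPPS}. Full raisings along a reduced word are the Pitman transforms of \cite{BBO}. For ordinary tableaux, the argument of Section~\ref{bij} is the Littlewood--Richardson rule for two rectangles. Our operators do not satisfy the relations of a crystal of type $A$, so that theory does not apply to them, and Lemma~\ref{three} takes its place.

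Section~\ref{defs} contains the definitions and Section~\ref{res} the results. Section~\ref{ops} introduces the local moves, and Section~\ref{arr} describes Gog and Magog triangles as arrays of tiles. The bijection is built in Section~\ref{bij}. Trapezoids are treated in Section~\ref{trap} and statistics in Section~\ref{stat}.

\section{Basic definitions}\label{defs}

\subsection{Triangles}
We use the conventions of \cite{BC2}. A Gelfand--Tsetlin triangle of size $n$ is a family $(X_{i,j})_{n\geq i\geq j\geq1}$ of positive integers with
\begin{equation}\label{GT}
X_{i+1,j}\leq X_{i,j}\leq X_{i+1,j+1}.
\end{equation}
Row $n$ is its top row.

\begin{definition}
A Gog triangle is a Gelfand--Tsetlin triangle $X$ with strictly increasing rows and top row $1,2,\ldots,n$. A Magog triangle is a Gelfand--Tsetlin triangle $Y$ with $Y_{j,j}\leq j$ for all $j$.
\end{definition}

An inversion of $X$ is a pair $(i,j)$ with $X_{i,j}=X_{i+1,j}$, and $\mu(X)$ is the number of inversions. For a Magog triangle we put
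$$\beta(Y)=\sum_jY_{n,j}-\sum_jY_{n-1,j},\qquad \delta(Y)=\sum_j(j-Y_{n,j}).$$
We call $\delta(Y)$ the deficiency of the top row.

\subsection{Trapezoids}
Let $m\geq0$, $1\leq k\leq h$ and $n=m+h$.

\begin{definition}
Consider families of positive integers indexed by the pairs $h\geq i\geq j\geq 1$ with $i-j<k$, and satisfying \eqref{GT}. Such a family $X$ is an $(m,h,k)$ Gog trapezoid if its rows increase strictly and $j\leq X_{i,j}\leq n$. Such a family $Y$ is an $(m,h,k)$ Magog trapezoid if $Y_{j,j}\leq m+j$.
\end{definition}

These are the trapezoids of \cite{K}, up to the reflection $X_{i,j}\mapsto n+1-X_{i,i+1-j}$ on the Gog side. For $m=0$ they are the right trapezoids of \cite{MRR,Z,BC2}.

\subsubsection{Minimal completion}
We complete a Gog trapezoid by putting $X_{i,j}=j$ for $i-j\geq k$ and adding $m$ rows by the second rule below. This identifies $(m,h,k)$ Gog trapezoids with the Gog triangles of size $n$ such that
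\begin{itemize}
\item[$(G_k)$] $X_{i,j}=j$ for $i-j\geq k$;
\item[$(G^m)$] for $n-m\leq i<n$, row $i+1$ consists of row $i$ and of the smallest positive integer missing from it.
\end{itemize}
We complete a Magog trapezoid by moving its entry $(i,j)$ to position $(m+i,m+j)$ and writing $1$ in all other positions. This identifies $(m,h,k)$ Magog trapezoids with the Magog triangles of size $n$ such that
\begin{itemize}
\item[$(M_k)$] $Y_{i,j}=1$ for $i-j\geq k$;
\item[$(M^m)$] $Y_{j,j}=1$ for $j\leq m$.
\end{itemize}

\subsection{Arrays}
An \emph{array} is a rectangle filled with the two tiles
$$\ta=\begin{tikzpicture}[scale=.7,baseline=7pt]
\draw[gray](0,0)rectangle(1,1);\draw[thick](0,.5)--(.5,1) (.5,0)--(1,.5);
\end{tikzpicture}\qquad\qquad
\tb=\begin{tikzpicture}[scale=.7,baseline=7pt]
\draw[gray](0,0)rectangle(1,1);\draw[thick](0,.5)--(.5,0) (.5,1)--(1,.5);
\end{tikzpicture}$$
The tile $\ta$ joins left to top and bottom to right. The tile $\tb$ joins left to bottom and top to right. The resulting curves pair the boundary points of the array, and may also form closed \emph{loops}.

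A row is a word in $\ta,\tb$. We write $x(t)$ for the number of letters $\ta$ among the first $t$ letters of the word $x$, which we continue by letters $\ta$ when necessary.

\begin{definition}
Let $x,y$ be words and $D(t)=x(t)-y(t)$. We write $x\preceq y$ if $\min(D(t-1),D(t))\leq0$ for all $t\geq1$. Consecutive rows of an array are \emph{ordered} if each is $\preceq$ the one below it.
\end{definition}

Equivalently, $x(t-1)\leq y(t)$ and $x(t)\leq y(t-1)+1$ for all $t\geq 1$. Let $x_i$ and $x_i'$ be the positions of the $i$-th $\ta$ and of the $i$-th $\tb$ in $x$. Then each of the following lines is equivalent to $x\preceq y$:
\begin{align}
y_i\leq x_i+1,&\qquad y_i<x_{i+1}\qquad\text{for all }i;\label{orda}\\
x'_i\leq y'_i+1,&\qquad x'_i<y'_{i+1}\qquad\text{for all }i.\label{ordb}
\end{align}
In \eqref{ordb} the left side of an inequality must exist whenever its right side does.

\subsection{The array of a Gog triangle}
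Let $X$ be a Gog triangle of size $n$. Let $Z_{l,1}<\dots<Z_{l,l}$ be the elements of $\{1,\ldots,n\}$ missing from row $n-l$ of $X$, where row $0$ is empty. The map $X\mapsto Z$ is the involution on Gog triangles which turns the alternating sign matrix upside down. Put $Z_{l,j}=j$ for $l>n$.

\begin{definition}
The array $U(X)$ has $n$ rows, numbered $0,\ldots,n-1$ from the top, each with $n$ letters $\ta$ and $n$ letters $\tb$. The $i$-th $\ta$ of row $r$ is in position
\begin{equation}\label{pos}
i+n+r+1-Z_{r+i,r+1}.
\end{equation}
We denote by $\ell(X)$ the number of loops of $U(X)$.
\end{definition}

The rows of $U(X)$ list the steps of the osculating paths of the alternating sign matrix.

\section{Results}\label{res}

\begin{theorem}\label{main}
The algorithm of Section~\ref{algo} is a bijection $\Phi$ from Gog triangles to Magog triangles of size $n$. If $Y=\Phi(X)$, then
\begin{enumerate}
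\item[(i)] for $1\leq k\leq n$, $X$ satisfies $(G_k)$ if and only if $Y$ satisfies $(M_k)$;
\item[(ii)] for $0\leq m<n$, $X$ satisfies $(G^m)$ if and only if $Y$ satisfies $(M^m)$;
\item[(iii)] $\beta(Y)=X_{1,1}$;
\item[(iv)] $\delta(Y)=\ell(X)\geq\mu(X)$.
\end{enumerate}
In particular, for all $m,h,k$, the map $\Phi$ restricts to a bijection between $(m,h,k)$ Gog trapezoids and $(m,h,k)$ Magog trapezoids.
\end{theorem}

Both $\Phi$ and its inverse take $O(n^3)$ local moves. Corollary~\ref{pent} translates the theorem to the pentagons of \cite{BC2} which are not cut on the left. We do not treat left trapezoids, nor the refinement by minima and maxima conjectured in \cite{MRR,K}.

\section{Operations on arrays}\label{ops}

An array is \emph{proper} if no curve joins two points of its left side or two points of its right side. All arrays in this section are proper.

\subsection{Blocks}\label{blocks}
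Consider a row $x$ and the row $y$ below it. We write this pair as a word in the columns
$$A=\binom{\ta}{\ta},\qquad B=\binom{\tb}{\tb},\qquad P=\binom{\ta}{\tb},\qquad Q=\binom{\tb}{\ta},$$
and we put $L=PQ$. A column $Q$ joins its two left points and a column $P$ joins its two right points. Hence the word does not begin with $Q$ or end with $P$. Cut it between any two consecutive letters, unless the first is $P$ or the second is $Q$. This is its unique factorization into \emph{blocks}
$$P^iCQ^j,\qquad i,j\geq0,\quad C\in\{A,B,L\}.$$
We call $C$ the \emph{core} of the block.

\begin{lemma}\label{move}
For $C\in\{A,B,L\}$, replacing $PC$ by $CQ$ changes neither the pairing of the boundary points nor the number of loops.
\end{lemma}
\begin{proof}
Each of $PA$, $AQ$, $PB$, $BQ$ consists of four arcs, one around each corner. Each of $PPQ$, $PQQ$ consists of these four arcs, a curve from the middle top point to the middle bottom point, and one loop.
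\end{proof}

Now ignore the cores, and match each $Q$ with a later $P$ as opening and closing brackets. The unmatched letters form a word $P^\varepsilon Q^\varphi$. If $\varepsilon>0$, the \emph{raising} $e$ replaces $PC$ by $CQ$ in the block of the last unmatched $P$. If $\varphi>0$, the \emph{lowering} $f$ replaces $CQ$ by $PC$ in the block of the first unmatched $Q$. These operations are inverse to each other, and they keep the array proper. The \emph{full raising} is $\hat e=e^\varepsilon$. It acts on all unmatched letters $P$.

Inside its block, $e$ turns the last $\ta$ of $x$ into $\tb$ and the last $\tb$ of $y$ into $\ta$. Likewise $f$ turns the first $\tb$ of $x$ into $\ta$ and the first $\ta$ of $y$ into $\tb$. If $|x|$ is the number of letters $\ta$ in the row $x$, then
\begin{equation}\label{eps}
\varphi-\varepsilon=|y|-|x|,\qquad \varepsilon=\max_{t\geq1}\min(D(t-1),D(t)).
\end{equation}
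For the second formula, observe that on a block $P^iCQ^j$ which starts with $D=d$, the maximum equals $d+i$. We shall use three consequences of this description.
\begin{itemize}
\item One has $x\preceq y$ if and only if $\varepsilon=0$.
\item Lowering a pair of rows never increases $\varepsilon$ for another pair, since it does not increase its function $D$.
\item The reflection in a horizontal line, which reverses the order of the rows and exchanges $\ta$ and $\tb$, commutes with $e$ and $f$. Indeed it fixes $P$ and $Q$ and exchanges $A$ and $B$.
\end{itemize}

\subsection{Three rows}
Let $e_1,e_2$ act on the upper and lower pair of three rows. On the rows $\mathtt{baaaba}$, $\mathtt{bababa}$, $\mathtt{bbabba}$, the products $e_1e_2^2e_1$ and $e_2e_1^2e_2$ lead to two different ordered arrays. So the order of the raisings matters, unlike for tableaux. The following property survives.

\begin{lemma}\label{three}
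Let $x,y,z$ be consecutive rows with $x\preceq y$. Let $y^\alpha$ be the middle row after $\alpha$ lowerings of $(x,y)$, where $0\leq\alpha\leq\varphi(x,y)$. Let $\hat y$ be the middle row after the full raising of $(y,z)$. Then
$$y^\alpha\preceq z\quad\Longleftrightarrow\quad \alpha\geq\varepsilon(y,z)\ \text{ and }\ x\preceq\hat y.$$
\end{lemma}

\begin{proof}
The letters $\ta$ of $y$ lying in one block of $(y,z)$ form an interval, which we call an \emph{upper segment}. Those lying in one block of $(x,y)$ form a \emph{lower segment}. The type of a segment is the core of its block. An upper segment of type $B$ or $L$ is followed by $\tb$, and a lower segment of type $B$ or $L$ is preceded by $\tb$.

Let $E$ consist of the last positions of each upper segment, as many as its block has unmatched letters $P$. Let $F$ consist of the first positions of each lower segment, as many as its block has unmatched letters $Q$. Then $\hat y$ is obtained from $y$ by changing the letters in $E$, and $y^\alpha$ by changing the first $\alpha$ letters in $F$.

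Define $E_0$ like $E$, but skipping the last position but one in type $A$ and the last position in type $L$. Define $F_0$ like $F$, but skipping the second position in type $A$ and the first position in type $L$. Write $E(t)$ for the number of elements of $E$ which are $\leq t$, and similarly for the other sets. Then
\begin{equation}\label{close}
E(t)\leq E_0(t)\leq E(t)+1,\qquad F_0(t)\leq F(t),
\end{equation}
and $E(t)=E_0(t)$, $F(t)=F_0(t)$ when the letter $t$ of $y$ is $\tb$.

\smallskip
\emph{Step 1: reduction to inequalities between these sets.}
Put $z_*(t)=z(t)+1$ if the letters $t,t+1$ of $z$ are $\tb\ta$, and $z_*(t)=z(t)$ otherwise. Put $x^*(t)=x(t)-1$ if the letters $t,t+1$ of $x$ are $\ta\tb$, and $x^*(t)=x(t)$ otherwise. For any word $w$, the relation $w\preceq z$ means $w(t)\leq z_*(t)$ for all $t\geq 1$, and $x\preceq w$ means $x^*(t)\leq w(t)$ for all $t\geq1$. We claim that
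$$E_0(t)=\max\Big(0,\ \max_{s\leq t}\,(y-z_*)(s)\Big),\qquad F_0(t)=\min_{s\geq t}\,(y-x^*)(s).$$
Indeed, consider a block $P^iCQ^j$ of $(y,z)$ which starts with $y-z=d$. The previous maximum is at least $d$. If $i\geq1$, the function $y-z_*$ takes the values $d+1,\ldots,d+i$ at the positions of the segment which are not skipped. It sets no new maximum elsewhere in the block. The number of these values which exceed the previous maximum is the number of unmatched letters $P$ in the block. This gives the first formula. The second follows from the same computation read from right to left.

Consequently $y^\alpha\preceq z$ if and only if $\min(\alpha,F(t))\geq E_0(t)$ for all $t$, that is, $\alpha\geq\varepsilon(y,z)$ and $E_0\leq F$ as functions. Likewise $x\preceq\hat y$ if and only if $E\leq F_0$. It remains to prove that $E\leq F_0$ is equivalent to $E_0\leq F$.

\smallskip
\emph{Step 2: for any integer $c$, if $E\leq F_0+c$ then $E_0\leq F+c$.}
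Suppose that $E\leq F_0+c$ and $E_0(t)>F(t)+c$ for some $t$. By \eqref{close},
$$E_0(t)-1=E(t)=F_0(t)+c=F(t)+c.$$
Since $E_0(t)>E(t)$, the positions $t$ and $t+1$ lie in one upper segment, of type $A$ or $L$. Moreover $E$ contains $t+1$, and it contains $t+2$ unless $y$ has a $\tb$ there. As $E\leq F_0+c$ with equality at $t$, the same is true of $F_0$.

Consider the lower segment containing $t+1$. If it has type $L$, or has type $A$ and does not start at $t+1$, then $t+1\in F_0$ forces $F(t)>F_0(t)$, which is false. If it has type $A$ and starts at $t+1$, then it contains $t+2$ and $F_0$ skips this position, which is also impossible. So it has type $B$. It starts after a letter $\tb$ in some position $t_0<t$, and $F$ contains $t_0+1,\ldots,t$. Therefore
$$E(t_0)=E_0(t_0)\geq E_0(t)-(t-t_0)>F(t)+c-(t-t_0)=F_0(t_0)+c,$$
a contradiction.

\smallskip
Taking $c=0$ gives one implication. Step 2 used only the description of the four sets by segments. Reading $y$ backwards exchanges the descriptions of $(E,E_0)$ and $(F,F_0)$. Step 2 for the reversed word, with $c=|F|-|E|$, gives the other implication.
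\end{proof}

\subsection{Sweeps}
Consider consecutive rows numbered $0,\ldots,q$ downwards, and let $e_r,f_r$ act on rows $r-1,r$. The \emph{sweep} of these rows applies $\hat e_1,\hat e_2,\ldots,\hat e_q$ in this order. Its \emph{exponents} $\alpha_1,\ldots,\alpha_q$ are the numbers of raisings made at each step.

\begin{lemma}\label{sweep}
If rows $1,\ldots,q$ are ordered, then $\alpha_1\geq\dots\geq\alpha_q$, and rows $0,\ldots,q$ are ordered after the sweep.

Conversely, suppose that rows $0,\ldots,q$ are ordered, that $\alpha_1\geq\dots\geq\alpha_q\geq0$, and that $f_q^{\alpha_q},\ldots,f_1^{\alpha_1}$ can be applied in this order. Then rows $1,\ldots,q$ of the result are ordered, and the sweep undoes these lowerings step by step.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{three}, with $\alpha=\alpha_r$, to rows $r-1,r,r+1$ just after step $r$. Since $y^\alpha$ and $z$ are the original rows $r$ and $r+1$, we get $\alpha_r\geq\alpha_{r+1}$ and $x\preceq\hat y$. These two words are the final rows $r-1$ and $r$.

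For the converse, rows $r-1,r$ are still ordered when $f_r^{\alpha_r}$ is about to be applied, since only other pairs have been lowered. So $\hat e_r$ undoes $f_r^{\alpha_r}$. At that moment rows $r-1,r,r+1$ satisfy $\varepsilon(y,z)=\alpha_{r+1}\leq\alpha_r$ and $x\preceq\hat y$. Lemma~\ref{three} gives $y^{\alpha_r}\preceq z$, and these two rows do not change afterwards.
\end{proof}

By reflection, the same statements hold for upward sweeps.

\section{Gog and Magog arrays}\label{arr}

An array with $n$ rows and $2n$ columns is \emph{grounded} if every point of its bottom side is joined to a point of its left or right side. By planarity these curves form $n$ nested arcs around each bottom corner. A grounded array is proper. Its top left tile is $\tb$ and its top right tile is $\ta$, so all its rows begin with $\tb$ and end with $\ta$. The \emph{depth} of such a row is
$$d(x)=\max_t\,(t-2x(t))-1.$$

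\begin{definition}
A Gog array is a grounded ordered array with $n$ letters $\ta$ in each row. A Magog array is a grounded ordered array whose top row has depth $0$.
\end{definition}

\subsection{Gog arrays}

\begin{prop}\label{gog}
The map $X\mapsto U(X)$ is a bijection from Gog triangles to Gog arrays.
\end{prop}
\begin{proof}
Formula \eqref{pos} encodes any array with $n$ letters of each kind in each row by integers $Z_{l,j}\geq j$, weakly decreasing in $l$. By \eqref{orda}, the array is ordered if and only if $Z_{l,j}\leq Z_{l+1,j+1}$ and $Z_{l,j}<Z_{l,j+1}$ wherever these are defined.

The last row of a grounded array has no factor $\ta\tb$, since such a factor joins two bottom points. So in a Gog array it is $\tb^n\ta^n$, and $Z_{n,n}=n$. This forces $Z_{l,j}=j$ for $l\geq n$, and $Z$ is a Gog triangle.

Conversely, if $Z$ is a Gog triangle, row $r$ begins with $\tb^{r+1}$ and ends with $\ta^{r+1}$. These two triangles of tiles lead all the side points to the bottom.
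\end{proof}

\subsection{Words}\label{words}
Give the tile in row $r$ and column $c$ the label $r+c$, where $0\leq r<n$ and $1\leq c\leq 2n$. If all tiles are $\ta$, there are $3n$ parallel curves. They run from \emph{inputs} on the left and bottom sides to \emph{outputs} on the top and right sides. Number them $1,\ldots,3n$ starting from the top left corner. A tile $\tb$ with label $s$ cuts the curves $s$ and $s+1$, joins their two incoming ends, and joins their two outgoing ends. It is the Temperley--Lieb generator of index $s$.

The \emph{word} of an array lists the labels of its tiles $\tb$, row by row from the bottom, each row from left to right. The pairing and the loops are those of the corresponding product of generators. Letters which differ by at least $2$ commute. The array is grounded if and only if inputs $s$ and $2n+1-s$ are joined for $s\leq n$, and input $s$ is joined to output $s$ for $s>2n$.

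\subsection{Magog arrays}
Let $T_{r,j}$ be the label of the $j$-th $\tb$ in row $r$. By \eqref{ordb}, the array is ordered if and only if
\begin{equation}\label{tab}
T_{r,j}\leq T_{r+1,j},\qquad T_{r,j}+2\leq T_{r+1,j+1},
\end{equation}
with the same convention on existence. So $T$ is a tableau. Its entries $T_{r,j}$ and $T_{r',j'}$ commute if $r<r'$ and $j<j'$. Up to commutations, the word can therefore be read column by column from the left, each column from the bottom. The top row has depth $0$ if and only if $T_{0,j}\geq2j-1$ for all $j$.

\begin{lemma}\label{col}
An ordered array is a Magog array if and only if $T$ has $n$ columns and the set of values in column $j$ is $\{2j-1,2j,\ldots,n+j-1\}$ for each $j$. Its number of loops is then the number of entries of $T$ equal to the entry below them.
\end{lemma}

\begin{proof}
Consider a Magog array. It has at most $n$ columns in $T$, since $2j-1\leq T_{0,j}\leq 2n$. We show by induction on $j$ that its first $j-1$ columns are as stated, and that their product has the following form:
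\begin{itemize}
\item inputs $n-j+2,\ldots,n+j-1$ form $j-1$ nested arcs;
\item outputs $1,\ldots,2j-2$ are joined in consecutive pairs;
\item the other inputs are joined in order to the outputs $2j-1,2j,\ldots$
\end{itemize}
Suppose this holds for some $j\leq n$. The remaining letters are all $\geq 2j-1$. One of them equals $2j-1$, since otherwise input $1$ would stay joined to an output. Hence column $j$ exists and $T_{0,j}=2j-1$.

The first letter $s$ read in this column joins the two inputs which lead to outputs $s$ and $s+1$. These inputs must have sum $2n+1$, so $s=n+j-1$. Suppose that the values $n+j-1,\ldots,s'$ have been read without a gap. The outputs $2j-1,\ldots,s'-1$ are still joined to inputs $\leq n$. A next letter $\leq s'-2$ would join two of these inputs, which is forbidden. So the column has no gap.

The first letter of the column creates an arc between two adjacent outputs. Each smaller value moves this arc one step to the left, and each repetition closes one loop. This gives the induction hypothesis for $j+1$ and the number of loops. The same computation shows that an ordered array with the stated columns is grounded.
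\end{proof}

For a Magog array and $n\geq i\geq j\geq1$, let $c_{i,j}$ be the number of entries $\leq i+j-1$ in column $j$ of $T$, and put
\begin{equation}\label{Y}
Y_{i,j}=i+1-c_{i,j}.
\end{equation}

\begin{prop}\label{magog}
Formula \eqref{Y} is a bijection from Magog arrays to Magog triangles. The array has $\delta(Y)$ loops.
\end{prop}
\begin{proof}
The numbers $c_{i,j}$ describe weakly increasing columns of length at most $n$, with the sets of values of Lemma~\ref{col}, if and only if
$$c_{j,j}\geq1,\qquad c_{i+1,j}>c_{i,j},\qquad c_{n,j}\leq n.$$
These conditions read $Y_{j,j}\leq j$, $Y_{i+1,j}\leq Y_{i,j}$ and $Y_{n,j}\geq1$. The second inequality in \eqref{tab} means $c_{i+1,j+1}\leq c_{i,j}+1$, that is, $Y_{i,j}\leq Y_{i+1,j+1}$.

Together these conditions give $c_{i+1,j+1}\leq c_{i+1,j}$, so the rows of $T$ increase strictly. The first column is $1,\ldots,n$ and all entries are less than $2n$, so $T$ does come from an array. Finally, column $j$ has $c_{n,j}-(n-j+1)=j-Y_{n,j}$ repetitions.
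\end{proof}

\section{The bijection}\label{bij}

\subsection{From Gog to Magog}\label{algo}
For $r\geq1$ let $\hat e_r$ be the full raising of rows $r-1,r$. Let $\hat e_0$ act on the top row $x$ alone: it turns into $\ta$ the letters $\tb$ at which $t-2x(t)$ reaches the values $2,3,\ldots,d(x)+1$ for the first time.

Given a Gog triangle $X$, start from $U(X)$. For $i=1,\ldots,n$ perform \emph{stage $i$}, which applies
$$\hat e_0,\ \hat e_1,\ \ldots,\ \hat e_{n-i}$$
in this order. Read $\Phi(X)$ from the final array by \eqref{Y}.

\begin{prop}\label{bijection}
The $n$ stages define a bijection from Gog arrays to Magog arrays which preserves the number of loops. If the top row of the Gog array has depth $d$, then the bottom row of its image has $n-d$ letters $\tb$.
\end{prop}

\begin{proof}
The \emph{double} of an array $U$ is obtained by placing its mirror image above it, in rows $-n,\ldots,-1$. The array $U$ is grounded if and only if, in the double, every bottom point is joined to a side point of the lower half. In that case the double is proper, and if $U$ has $\ell$ loops then the double has $2\ell+n$ loops.

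In the middle pair of rows of the double, the letters $\tb,\ta$ of row $0$ give columns $P,Q$, so all cores are $L$. It follows that $\varepsilon$ is the depth of row $0$, and that the full raising of this pair acts on row $0$ as $\hat e_0$.

We now work with all proper arrays having $2n$ columns and rows $-n,\ldots,n-1$. The operators $e_r,f_r$ act on rows $r-1,r$, and the \emph{weight} of a row $x$ is $|x|-n$. Let $\mathcal G$ be the set of these arrays in which each half is ordered and all weights are $0$. Let $\mathcal M$ be the set of those which are ordered and have weights of the form
$$-\lambda_1,\ldots,-\lambda_n,\ \lambda_n,\ldots,\lambda_1$$
from top to bottom. By \eqref{eps}, this implies $\lambda_1\geq\dots\geq\lambda_n\geq0$.

Place the operator $\hat e_{j-i}$ in the cell $(i,j)$ of an $n\times n$ grid. Apply these operators in any order compatible with the product order on the cells. Incomparable cells act on disjoint rows. Hence the result, and the number $\alpha_{i,j}$ of raisings made in the cell $(i,j)$, do not depend on the chosen order.

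\smallskip
\emph{The grid maps $\mathcal G$ into $\mathcal M$.}
Line $i$ of the grid is the sweep of rows $-i,\ldots,n-i$. Apply the lines one after the other. By Lemma~\ref{sweep} and induction, rows $-i,\ldots,n-i$ are ordered after line $i$, and $\alpha_{i,j}\geq\alpha_{i,j+1}$. So rows $-n,\ldots,0$ of the result are ordered. Using the columns of the grid instead, rows $-1,\ldots,n-1$ are ordered and $\alpha_{i,j}\geq\alpha_{i+1,j}$. Thus the whole result is ordered.

Put $\lambda_i=\alpha_{i,i}$, and apply the grid hook by hook. After the cell $(1,1)$, row $0$ has weight $\lambda_1$ and row $1$ has weight $0$. By \eqref{eps} we have $\alpha_{1,2}\geq\lambda_1$, so $\alpha_{1,2}=\lambda_1$, and the two weights are exchanged. Continuing in this way, all exponents in the first hook equal $\lambda_1$. After this hook the extreme rows have weights $-\lambda_1$ and $\lambda_1$, and the others have weight $0$. By induction $\alpha_{i,j}=\lambda_{\min(i,j)}$, and the result lies in $\mathcal M$. Since the final weights determine the exponents, the map is injective.

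\smallskip
\emph{The map is onto $\mathcal M$.}
Given an array in $\mathcal M$, go through the grid in reverse order, applying $f_{j-i}^{\lambda_{\min(i,j)}}$ in the cell $(i,j)$. Hook by hook, the weights retrace their steps. All these lowerings are defined, because $\varphi\geq|y|-|x|$, and the final weights are $0$.

Now perform the same lowerings line by line. Suppose that rows $-i,\ldots,n-1$ are ordered before line $i$ is undone. By the converse part of Lemma~\ref{sweep}, rows $-i+1,\ldots,n-i$ are ordered afterwards, and the sweep reverses this operation. The pairs further down stay ordered, since only other pairs were lowered. By induction the lower half of the result is ordered, and the grid maps the result back to the given array. Using columns, the upper half is ordered too.

\smallskip
This bijection $\mathcal G\to\mathcal M$ preserves the pairing and the number of loops, by Lemma~\ref{move}. It commutes with the reflection, which transposes the grid. Therefore it restricts to a bijection from doubles of Gog arrays to doubles of Magog arrays. On the lower half, the $i$-th hook acts as stage $i$. Finally, $\lambda_1$ is both the initial depth of row $0$ and the final weight of row $n-1$.
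\end{proof}

Propositions~\ref{gog}, \ref{magog} and \ref{bijection} show that $\Phi$ is a bijection. We record two facts for later use. The array stays grounded throughout the algorithm. At the beginning of stage $i$, rows $0,\ldots,n-i$ are ordered, by Lemma~\ref{sweep} applied in the double.

\subsection{Inverse map}
Given $Y$, form its Magog array. Column $j$ of $T$ has length $n+1-Y_{n,j}$, so that $\lambda_i=\#\{j:Y_{n,j}>i\}$. For $i=n,\ldots,1$ apply $f_{n-i}^{\lambda_i},\ldots,f_1^{\lambda_i},f_0^{\lambda_i}$, where $f_0$ is computed in the double. The result is $U(X)$.

\subsection{An example}
The following triangles correspond under $\Phi$.
$$X=\begin{matrix}1&&2&&3&&4\\&1&&3&&4\\&&2&&3\\&&&2\end{matrix}\qquad\qquad
Y=\begin{matrix}1&&1&&2&&2\\&1&&1&&2\\&&1&&2\\&&&1\end{matrix}$$
Starting from $U(X)$, the first stage is
$$\rows{bbbabaaa}{bbababaa}{bbbabaaa}{bbbbaaaa}\ \xrightarrow{\hat e_0}\
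\rows{baaabaaa}{bbababaa}{bbbabaaa}{bbbbaaaa}\ \xrightarrow{\hat e_1}\
\rows{babababa}{baabaaaa}{bbbabaaa}{bbbbaaaa}\ \xrightarrow{\hat e_2}\
\rows{babababa}{babbabaa}{bbaaaaaa}{bbbbaaaa}\ \xrightarrow{\hat e_3}\
\rows{babababa}{babbabaa}{bbabbaaa}{bbaaaaaa}$$
and the other stages do nothing. The columns of the final tableau are $(1,2,3,4)$, $(3,4,4,5)$, $(5,5,6)$ and $(7,7,7)$.

Here $X$ has three inversions and four loops, and $\delta(Y)=4$. It falls under the exceptional case in the table of \cite[Section 10]{BC2}, where the standard procedure fails. The additional loop accounts for the additional unit subtracted from the top row in that table.

\section{Trapezoids}\label{trap}

\subsection{The parameter $k$}
Condition $(G_k)$ says that row $i$ of $X$ contains $1,\ldots,i-k$ for all $i$, that is, $Z_{l,1}>n-l-k$ for all $l$. By \eqref{pos}, this means that at most $l+k$ letters $\tb$ precede the $l$-th $\ta$ in the top row of $U(X)$. So $(G_k)$ holds if and only if this row has depth at most $k$.

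By \eqref{GT}, condition $(M_k)$ is equivalent to $Y_{n,j}=1$ for $j\leq n-k$. This says that the first $n-k$ columns of $T$ have length $n$, or that the bottom row of the Magog array has at least $n-k$ letters $\tb$. Proposition~\ref{bijection} now gives part (i) of Theorem~\ref{main}.

\subsection{The parameter $m$}
Consider rows $R_0,R_1,\ldots$ of an array. Let $p_1<p_2<\cdots$ be the positions of the letters $\ta$ in $R_0$, and put $p_0=0$. We say that the rows satisfy $(S_m)$ if
$$\text{the $i$-th $\ta$ of $R_r$ is in position $p_i+r$ whenever $r+i\leq m$.}$$
For $U(X)$ this reads $Z_{l,j}=Z_{l+1,j+1}$ for $l<m$. In other words, row $l$ of $Z$ is row $l+1$ without its smallest element. So $U(X)$ satisfies $(S_m)$ if and only if $X$ satisfies $(G^m)$.

\begin{lemma}\label{stage}
Let $N\geq m\geq2$. Suppose that a stage acts on the rows $R_0,\ldots,R_{N-1}$ and turns them into $R'_0,\ldots,R'_{N-1}$. Assume that the old rows satisfy $(S_{m-1})$ and that $R_{m-1}$ begins with $\tb^{m-1}$. Then the new rows have these two properties too. Moreover, the old rows satisfy $(S_m)$ if and only if
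\begin{enumerate}
\item[(a)] $R'_{m-1}$ begins with $\tb^m$, in the case $N=m$;
\item[(b)] the new rows satisfy $(S_m)$, in the case $N>m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_r$ be row $r$ just after $\hat e_r$. Thus $\hat e_{r+1}$ turns the pair $(w_r,R_{r+1})$ into $(R'_r,w_{r+1})$. We have $p_1\geq2$, and by $(S_{m-1})$ and \eqref{orda} we have $p_{i+1}\geq p_i+2$ for $1\leq i\leq m-2$.

For $0\leq r\leq m-1$ put $s=m-1-r$. We show by induction on $r$ that, among the first $p_s+r$ positions, $w_r$ has its letters $\tb$ exactly at
$$1,\ldots,r\qquad\text{and}\qquad p_i+r+1\quad(0\leq i<s).$$
Let $\sigma_r$ be the next letter of $w_r$. For $r=0$ the claim follows from the definition of $\hat e_0$, which also shows that $\sigma_0$ is the letter of $R_0$ in position $p_{m-1}+1$.

Let $r\leq m-2$. The first $s-1$ letters $\ta$ of $R_{r+1}$ are in the positions $p_i+r+1$. By \eqref{orda}, the position $u$ of the next one satisfies
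$$v\leq u\leq p_s+r+1,\qquad\text{where }v=p_{s-1}+r+2.$$
For $s=1$ the lower bound is the assumption on $R_{m-1}$. Hence the pair $(w_r,R_{r+1})$ begins with $B^{r+1}$, followed by $s$ blocks which start in the positions $p_{i-1}+r+2$, $1\leq i\leq s$. The first $s-1$ of them have the form $P\cdots PL$. The last one starts at $v$. Its core is $L$ if $u=p_s+r+1$ and $\sigma_r=\tb$, and it is $A$ otherwise.

All letters $P$ before these cores are unmatched, so the full raising brings each core to the start of its block. This proves the claim for $w_{r+1}$. It also shows that $\sigma_{r+1}$, which is in position $v$, equals $\tb$ exactly when the last core is $L$. Finally, the first $s$ letters $\ta$ of $R'_r$ are in the positions $p'_i+r$, where $p'_i=p_{i-1}+2$.

So the new rows satisfy $(S_{m-1})$. The word $w_{m-1}$ begins with $\tb^{m-1}\sigma_{m-1}$. A raising creates no $\ta$ in the upper row, so $R'_{m-1}$ begins with $\tb^{m-1}$. The old rows satisfy $(S_m)$ if and only if $u=p_s+r+1$ at every step, and for $r=0$ this equality forces $\sigma_0=\tb$, by \eqref{orda}. Therefore they satisfy $(S_m)$ if and only if $\sigma_{m-1}=\tb$. This proves (a).

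Now let $N>m$. Suppose first that $\sigma_{m-1}=\tb$, so that all the cores above are $L$. Fix $r\leq m-2$, with $s$ and $v$ as before. The row $R'_{r+1}$ has exactly $s-1$ letters $\ta$ in its first $v$ positions, one in each block of the next step. The $s$-th $\ta$ of $R'_r$ is in position $v$, and $R'_r\preceq R'_{r+1}$. So the $s$-th $\ta$ of $R'_{r+1}$ is in position $v+1=p'_s+r+1$, and the new rows satisfy $(S_m)$.

Suppose next that $\sigma_{m-1}=\ta$. Then $w_{m-1}$ has letters $\ta$ in the positions $m,\ldots,u$, where $u$ is the position of the first $\ta$ of $R_{m-1}$. The first $\ta$ of $R_m$ is in some position $u'\leq u+1$. The raising $\hat e_m$ can remove the letter $\ta$ in position $m$ only if a block $P^iBQ^j$ starts there, with $i\geq1$, and all its letters $P$ are unmatched. Such a block has letters $\tb$ in the positions $m,\ldots,u+1$ of $R_m$, so $u'<m$. But then column $u'$ is a $Q$ with no $P$ before it, and the $P$ in column $m$ is matched. Hence $R'_{m-1}$ has an $\ta$ in position $m$. As $p'_1+m-1=m+1$, the new rows do not satisfy $(S_m)$.
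\end{proof}

We prove part (ii) of Theorem~\ref{main} by induction on $m$. For $m\leq1$ both conditions always hold. Let $m\geq2$. If $(G^{m-1})$ fails, then so does $(M^{m-1})$, and both $(G^m)$ and $(M^m)$ fail.

Otherwise, apply Lemma~\ref{stage} to the stages with $N=n,n-1,\ldots,m$. Later stages do not touch row $m-1$. Hence $(G^m)$ holds if and only if row $m-1$ of the Magog array begins with $\tb^m$. This means $T_{m-1,m}=2m-1$, that is, $c_{m,m}\geq m$, or $Y_{m,m}=1$. By \eqref{GT} this is $(M^m)$.

\section{Statistics}\label{stat}

\subsection{Loops and inversions}
Propositions~\ref{magog} and \ref{bijection} give $\delta(Y)=\ell(X)$. We now compare $\ell$ with $\mu$. By \eqref{pos} and \eqref{orda}, each equality $Z_{l,j}=Z_{l+1,j+1}$ with $l<n$ gives its own factor $PQ$ in $U(X)$, hence its own loop.

With $i=n-l$, the common value of such an equality is an integer $c$ with $X_{i,t}<c<X_{i-1,t}$ for some $t\leq i$, and conversely. Here we put $X_{i-1,i}=n+1$. The number of these equalities is therefore
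$$\mu(X)+\sum_{i=1}^n\sum_{t=1}^i(X_{i-1,t}-X_{i,t}-1).$$
The double sum telescopes to $n(n+1)-2\binom{n+1}2=0$. So there is one such loop for each inversion, which completes the proof of part (iv).

\subsection{The $\beta$ statistic}
Let $W$ be the word of a grounded array. A letter $s$ which can be brought to the front by commutations joins the inputs $s$ and $s+1$, so it equals $n$. Applying this to the first letter $\geq j$, or to the first letter $\leq j$, we obtain:
\begin{itemize}
\item[$(*)$] a letter $j>n$ has some $j-1$ before it, and a letter $j<n$ has some $j+1$ before it.
\end{itemize}
Call an occurrence of $j$ in $W$ \emph{initial} if no $j+1$ comes before it, and all the letters $j-1$ and $j$ before it are initial. Initial letters are $\geq n$, by $(*)$. Let $\rho(W)$ be the number of initial occurrences, minus the number of distinct values among them. Commutations do not change $\rho$.

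\begin{lemma}\label{rho}
The number $\rho$ does not decrease during the algorithm.
\end{lemma}

\begin{proof}
Let $j$ be the label of the lower tile of the column $P$ in a move $PC\to CQ$. For $C=A$, the letter $j$ passes to the upper row by commutations. For $C=L$ and $C=B$, the move is, up to commutations, the replacement of a factor
$$(j,j+1,j+1)\to(j,j,j+1),\qquad\text{respectively}\qquad(j,j+1,j)\to(j,j-1,j).$$

In the first case, if the first $j$ is initial, then by $(*)$ all three letters are initial in both words. Otherwise none of them is. No other letter changes its status, so $\rho$ is unchanged.

In the second case the last $j$ is not initial. If the letter $j+1$ is initial, it is the only initial letter of that value, so it contributes nothing to $\rho$. An initial letter after the factor is none of $j-1,j,j+1$. It is not $j-2$ either, since then $j>n$, and some $j-1$ would come before it. So all other initial letters stay initial, and $\rho$ does not decrease.

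Finally, a single raising $e_0$ deletes from the top row a letter $j+1$ which comes immediately after $j$ and is followed only by letters $\geq j+3$. If this letter is initial, it is the only initial letter of its value. So $\rho$ is unchanged.
\end{proof}

The word of $U(X)$ begins with $n,n+1,\ldots,2n-1$, and only the letter $2n-1$ can be initial again. By \eqref{pos}, this letter occurs in a row $r<n-1$ if and only if $Z_{n-1,r+1}>r+1$, that is, $r+1\geq X_{1,1}$. By \eqref{tab} these rows do not contain $2n-2$, so all these occurrences are initial. Hence $\rho=n-X_{1,1}$.

In a Magog array, read by columns, the initial letters are the entries $n+j-1$ of column $j$, for all $j$. Put $Y_{n-1,n}=n$. By \eqref{Y},
$$\rho=\sum_{j=1}^n(Y_{n-1,j}-Y_{n,j})=n-\beta(Y).$$
Lemma~\ref{rho} now gives $\beta(\Phi(X))\leq X_{1,1}$ for every $X$.

The mean of $X_{1,1}$ is $(n+1)/2$, by the reflection of Gog triangles. Now fix all rows of a Magog triangle except the top one, and put $Y_{n-1,0}=1$. The entries $Y_{n,j}$ range independently over the intervals $[Y_{n-1,j-1},Y_{n-1,j}]$, whose lengths add up to $n-1$. So the mean of $\rho$ is $(n-1)/2$, and the mean of $\beta$ is $(n+1)/2$. Since $\Phi$ is a bijection, the inequality $\beta(\Phi(X))\leq X_{1,1}$ must be an equality for every $X$. This proves part (iii) and completes the proof of Theorem~\ref{main}.\qed

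\subsection{Pentagons}
Let $S$ be the Sch\"utzenberger involution. A GOGAm triangle is the image of a Magog triangle by $S$. In \cite{BC2}, an $(n,n,k,h)$ pentagon is the part $i\leq h$, $i-j<k$ of a triangle of size $n$, and we may assume $k\leq h$. The Gog pentagons of this shape are the $(n-h,h,k)$ Gog trapezoids.

\begin{cor}\label{pent}
The map $S\circ\Phi$ induces a bijection between $(n,n,k,h)$ Gog pentagons and $(n,n,k,h)$ GOGAm pentagons which preserves the bottom entry.
\end{cor}

\begin{proof}
Subtract $1$ from all entries and view triangles as semistandard tableaux. The involution $S$ preserves the shape and reverses the content. In particular the bottom entry of $S(Y)$ is $\beta(Y)$.

A tableau is GOGAm if and only if, for each $j$, the letters $>n-j$ of its reading word contain no weakly increasing subword of length $j$, see \cite{BC1}. This property survives the deletion of all rows after the $k$-th and of all letters $>h$. So GOGAm pentagons correspond to GOGAm tableaux with at most $k$ rows and no letter $>h$. Their images by $S$ are the Magog tableaux with at most $k$ rows and no letter $\leq n-h$. These are the conditions $(M_k)$ and $(M^{n-h})$, and Theorem~\ref{main} applies.
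\end{proof}

\end{document}
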